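\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Lp}{\mathcal{L}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cl}{\mathfrak{d}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\Zu}{Z^{\mathrm u}}
\newcommand{\Zs}{Z^{\mathrm s}}
\newcommand{\cu}{\chi^{\mathrm u}}
\newcommand{\cs}{\chi^{\mathrm s}}
\newcommand{\Lip}{\mathrm{Lip}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Nonlinear Landau damping in dispersing billiards}
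\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove nonlinear Landau damping for the Vlasov equation on a finite horizon Sinai billiard table, with specular reflection and a smooth interaction kernel. For small perturbations of a Penrose stable equilibrium, the self-consistent force decays exponentially and the distribution converges weakly to a function of the speed. The perturbation need only be bounded and of bounded variation. It and the gradient of the equilibrium are supported in a compact set of nonzero velocities. For a repulsive interaction of any strength, every nonincreasing equilibrium of this kind is stable. The proof rests on transfer operator estimates which are uniform over a class of time-dependent forces.
\end{abstract}

\maketitle

\section{Introduction}

A collisionless gas can relax to equilibrium even though its motion is reversible. Landau \cite{La} found this effect for the linearized Vlasov equation, and Penrose \cite{Pe} gave a criterion for linear stability. On the flat torus, Mouhot and Villani \cite{MV} proved nonlinear damping for analytic data, and their result has been extended to sharp Gevrey classes \cite{BMM,IPWW}. In Sobolev spaces plasma echoes are an obstruction \cite{Be}, unless the interaction has finitely many modes \cite{FR}. At low regularity there are undamped waves arbitrarily close to stable equilibria \cite{LZ}.

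The picture changes when the free motion is chaotic. Chaubet, Han-Kwan and Rivi\`ere \cite{CHR} proved exponential damping on closed manifolds with Anosov geodesic flow. They treat smooth kernels and data which are small in $C^k$, for large $k$, and supported away from zero velocity. The case of a nonzero equilibrium is left open there. A discrete time analogue for weakly coupled Anosov maps was obtained earlier in \cite{BLS}.

Much less is known for a gas confined by reflecting walls. Global existence has been proved in convex domains \cite{HV,CI}, and asymptotic stability in a half-space with gravity and prescribed inflow \cite{Ki}. Castorrini \cite{Ca} recently derived a thermostatted Vlasov equation in a dispersing billiard and studied it on finite time intervals. We know of no proof of nonlinear Landau damping in a bounded domain with specular walls, apart from domains which unfold to a torus. The periodic Lorentz gas is a natural candidate, since its flow mixes exponentially \cite{BDL}. However, grazing collisions destroy the smoothness of solutions, so the microlocal spaces of \cite{CHR} are not available.

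In this paper we establish Landau damping for the finite horizon Lorentz gas with a smooth mean-field interaction. Specifically, we show that:
\begin{itemize}
\item[(i)] under an external force decaying at a small exponential rate, the spatial density becomes uniform at that same rate;
\item[(ii)] Penrose stable equilibria which are flat near zero velocity are asymptotically stable, even for discontinuous perturbations;
\item[(iii)] the Penrose condition holds for all nonincreasing equilibria in this class if the interaction is repulsive.
\end{itemize}
As in \cite{CHR}, we do not treat the Coulomb kernel or perturbations reaching zero velocity.

Our approach combines estimates of Lasota--Yorke type, uniform over a class of perturbed billiards, with closeness of the transfer operators in a weak sense. This scheme is due to Keller and Liverani \cite{KL}, and Demers and Zhang \cite{DZ} carried it out for billiard maps under stationary forces. It yields H\"older dependence on the force. That is not enough here, because a bootstrap argument cannot afford any loss in the exponent. We obtain Lipschitz dependence, up to a slowly growing factor, by integrating by parts in the unstable direction as in \cite{Ru}. The singularities produce boundary terms, as they do in the log-Lipschitz estimates of Chernov and Dolgopyat \cite{CD}. The main new step is to show that these terms are small for a solution which is already weakly close to equilibrium. This gain absorbs the growing factor. The only substantial result about billiards that we quote is the mixing theorem of \cite{BDL}.

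Section~\ref{results} defines the class of forces and states our results. Section~\ref{common} collects the geometric properties shared by all forces in the class. The uniform estimates, Theorem~\ref{thm:uniform}, are proved in Section~\ref{uniform}, and the decay estimate, Theorem~\ref{thm:decay}, in Section~\ref{decay}. The applications to the Vlasov equation are proved in Section~\ref{vlasov}.

\section{Setting and Results}\label{results}

We first state two results on billiards under prescribed forces, and then apply them to the self-consistent problem.

\subsection{A class of time-dependent forces}

Let $Q$ be obtained from $\T^2$ by removing the interiors of finitely many disjoint convex scatterers, with $C^3$ boundaries of strictly positive curvature $\mathcal K$. We assume finite horizon: every sufficiently long straight segment meets the interior of a scatterer. Let $d(x)$ be the signed distance to $\partial Q$, positive in $Q$, and let $R_x$ be the reflection across the tangent line at $x\in\partial Q$. Set $X=Q\times\R^2$ and $\langle a,b\rangle=\int_X ab\,dx\,dv$. We fix $0<v_-<v_+$ and put
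\[
X_0=\{(x,v)\in X: v_-\le |v|\le v_+\},\qquad X_1=\{(x,v)\in X: v_-/2\le |v|\le 2v_+\}.
\]

Let $\F=\F(\ve_0)$ be the class of forces $E=-\nabla_x\phi$ on $\R\times\T^2$ such that
\begin{itemize}
\item[{\bf(H1)}] $|E(t)|_{C^2}\le\ve_0$ for all $t$;
\item[{\bf(H2)}] $|E(t)-E(s)|_\infty\le|t-s|$ for all $s,t$;
\item[{\bf(H3)}] $\int_\R|E(t)|_\infty\,dt\le\ve_0$.
\end{itemize}
This class is convex and invariant under shifts and reversal of time. A particle obeys $\dot x=v$, $\dot v=E(t,x)$ in $Q$, and $v$ is replaced by $R_xv$ on $\partial Q$. By {\bf(H3)} its speed changes by at most $\ve_0$. The flow $\Phi_{s\to t}$ from time $s$ to time $t$ preserves Lebesgue measure, and the \emph{transfer operator} is
\[
\Lp(t,s)a=a\circ\Phi_{t\to s}.
\]
We write $\Lp'$ for the operator of a second force $E'$, and $\Lp_0(t-s)$ for that of the zero force. Let $Pa$ be the average of $a$ over position and direction. It is a function of $|v|$.

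Let $\B$ be the space of bounded functions of bounded variation on $X$ which are supported in $X_1$. No boundary condition is imposed. With $\Var a$ the total variation of $\nabla a$ in the interior of $X$, and $\theta<1$ from Section~\ref{hyp}, set
\[
\|a\|=|a|_\infty+\Var a,\qquad \|a\|_\tau=|a|_\infty+\theta^\tau\Var a .
\]
Let $\D\subset\B$ consist of the Lipschitz functions satisfying $b(x,v)=b(x,R_xv)$ on $\partial Q$. The norm $|\cdot|_{\Lip}$ includes the sup norm, and $|\cdot|_1$ is the $L^1$ norm.

For small $\rho$ we define the smoothing operator $S_\rho a=q_\rho\,(j_\rho*a)$. Here $j_\rho$ is a standard radial mollifier supported in the $\rho$-ball of $\R^4$, and $a$ is extended by zero. The cutoff $q_\rho(x)\in[0,1]$ vanishes for $d\le A_1\rho$, equals $1$ for $d\ge2A_1\rho$, and has gradient $O(1/\rho)$. The constant $A_1\ge2$ comes from Lemma~\ref{lem:trans}. The operator $S_\rho$ does not increase $|\cdot|_\infty$ or $|\cdot|_1$, and
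\begin{equation}\label{eq:S}
|S_\rho a|_{C^1}\le C\rho^{-1}|a|_\infty,\qquad \Var S_\rho a\le C\|a\|,\qquad |a-S_\rho a|_1\le C\rho\|a\|.
\end{equation}

\subsection{Uniform estimates for the forced billiard}

\begin{theorem}\label{thm:uniform}
There exists $\nu\in(0,1)$ such that for every $\sigma>0$ there are $\ve_0,C>0$ with the following properties. Let $E,E'\in\F(\ve_0)$, $s_0\le s\le t$ and $a,b\in\B$, and put $N=Ce^{\sigma(t-s_0)}$.
\begin{itemize}
\item[(a)] With $F=\Lp(s,s_0)a$, we have $|\langle F-S_\rho F,\Lp(s,t)b\rangle|\le N\rho\,\|a\|_{s-s_0}\|b\|$.
\item[(b)] If $E=E'$ on $[s_0,s)$, then
\[
|\langle(\Lp-\Lp')(t,s_0)a,b\rangle|\le N\|a\|_{s-s_0}\|b\|\int_s^t|E-E'|_{C^1}.
\]
\item[(c)] If in addition $|a|_\infty\le1$ and $b\in\D$, then
\[
|\langle(\Lp-\Lp')(t,s_0)a,b\rangle|\le N\Big(|a|_1^\nu+\theta^{(s-s_0)/2}(1+\Var a)\Big)|b|_{\Lip}\sup_{[s,t]}|E-E'|_{C^1}.
\]
\end{itemize}
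By time reversal, the corresponding statements hold for $s_0\ge s\ge t$.
\end{theorem}

The factor $N$ prevents us from using (b) directly in a bootstrap. Part (c) allows us to remove it.

\begin{theorem}\label{thm:decay}
There exist $\beta,\gamma_0>0$ such that for every $\gamma\in(0,\gamma_0]$ there are $\ve_1,C>0$ with the following property. Let $E$ be a gradient force on $[0,\infty)\times\T^2$ satisfying {\bf(H2)} and $|E(t)|_{C^2}\le\ve e^{-\gamma t}$, where $0\le\ve\le\ve_1$. Let $a\in\B$ be supported in $X_0$. Then for all $\psi\in C^2(Q)$ with $\int_Q\psi=0$, all $b\in\B$ and all $t\ge0$,
\begin{align}
|\langle\Lp(t,0)a,\psi\rangle|&\le C\big(e^{-(1+\beta)\gamma t}+\ve e^{-\gamma t}\big)\|a\|\,|\psi|_{C^2},\label{eq:sharp}\\
|\langle\Lp(t,0)a,b-Pb\rangle|&\le Ce^{-\gamma t/3}\|a\|\,\|b\|.\label{eq:crude}
\end{align}
\end{theorem}

\subsection{Applications to the Vlasov equation}

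Let $K\in C^\infty(\T^2\times\T^2,\R)$ satisfy $\int_QK(x,y)\,dy=0$. This normalization expresses the presence of a neutralizing background. Put $\sK g(x)=\int_XK(x,y)g(y,v)\,dy\,dv$. We consider
\begin{equation}\label{eq:V}
\partial_tf+v\cdot\nabla_xf-\nabla\phi\cdot\nabla_vf=0,\qquad \phi=\sK f,\qquad f(t,x,v)=f(t,x,R_xv)\ \text{ on }\partial Q.
\end{equation}
An \emph{equilibrium} will mean a $C^2$ function $\mu=\mu(|v|)\ge0$ which is constant for $|v|\le v_-$ and vanishes for $|v|\ge v_+$. Then $\sK\mu=0$, so $\mu$ is a stationary solution.

Let $f(0)=\mu+g_0$, with $g_0\in\B$ supported in $X_0$. Under a force $-\nabla\phi\in\F$, the function with this initial value which is constant along trajectories is
\begin{equation}\label{eq:mild}
f(t)=\mu+\Lp(t,0)g_0+\int_0^t\Lp(t,s)\big(\nabla\phi(s)\cdot\nabla_v\mu\big)\,ds.
\end{equation}
It equals the constant $\mu(0)$ for $|v|<v_-/2$, so the motion of slow particles plays no role. We call $f$ a \emph{solution} of \eqref{eq:V} if \eqref{eq:mild} holds with $\phi=\sK f$, and $-\nabla\phi$ agrees with an element of $\F$ on each bounded time interval.

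The linearized problem is governed by the operators
\[
G(\tau)\phi=\sK\Lp_0(\tau)(\nabla\phi\cdot\nabla_v\mu)
\]
on $C^3(\T^2)$. They decay exponentially by Lemma~\ref{lem:mix}. Let $\widehat G(z)=\int_0^\infty e^{-z\tau}G(\tau)\,d\tau$. The \emph{Penrose condition} is the following.
\begin{itemize}
\item[{\bf(P)}] For every $z$ with $\operatorname{Re}z\ge0$, the operator $1-\widehat G(z)$ is injective.
\end{itemize}

\begin{theorem}\label{thm:main}
Let $\mu$ be an equilibrium satisfying {\bf(P)}. There exist $\gamma,\ve_*,C>0$ such that for every $g_0\in\B$ supported in $X_0$ with $\|g_0\|\le\ve_*$, equation \eqref{eq:V} has a unique global solution with $f(0)=\mu+g_0$. It satisfies
\[
|\phi(t)|_{C^3}\le C\|g_0\|e^{-\gamma t},\qquad t\ge0.
\]
Moreover, there is a bounded function $f_\infty=f_\infty(|v|)$ such that
\[
|\langle f(t)-f_\infty,b\rangle|\le C\|g_0\|\,|b|_{C^1}e^{-\gamma t/3}\qquad\text{for all }b\in C^1(X).
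\]
\end{theorem}

We call $K$ \emph{repulsive} if the bilinear form $\iint K(x,y)\varrho(x)\varrho'(y)\,dx\,dy$ is symmetric and nonnegative on functions of mean zero on $Q$. An example is $W(x-y)$ minus its average over $y\in Q$, where $W$ is even with nonnegative Fourier coefficients.

\begin{theorem}\label{thm:penrose}
Condition {\bf(P)} holds if $|\mu|_{C^2}$ is sufficiently small. It also holds whenever $K$ is repulsive and $\mu$ is nonincreasing.
\end{theorem}

\begin{remark}
Taking $\mu=0$ and rescaling $f$, we obtain damping for an arbitrary datum in $\B$ supported in $X_0$, provided the interaction is weak enough. This includes indicator functions of smooth regions of phase space.
\end{remark}

\section{Common Properties of the Forced Billiards}\label{common}

Throughout, $E\in\F(\ve_0)$ with $\ve_0$ small, and all speeds lie in $[v_-/4,4v_+]$. This range leaves room for the small changes of support caused by the flow and by $S_\rho$, and integrals are taken over it. In Sections~\ref{common} and~\ref{uniform}, the constants $c,C$ and those implicit in $\asymp$ depend only on $Q$ and $v_\pm$. Constants $C_\sigma$ may also depend on a small $\sigma>0$.

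\subsection{Encounters with the scatterers}

Since $\mathcal K>0$ and the force is small, there is $d_0>0$ such that along any solution of $\ddot x=E$,
\begin{equation}\label{eq:convex}
\ddot d\asymp1\qquad\text{whenever } |d|\le d_0\text{ and }|\dot d|\le|v|/2.
\end{equation}
An \emph{encounter} is either a collision or a \emph{near miss}, that is, a local minimum of $d$ with value in $(0,d_0]$. Its \emph{clearance} is $\cl=\cos^2\vf$ for a collision at angle $\vf$ to the normal, and $\cl=d$ for a near miss. Suppose $\cl$ is small and we continue the incoming arc through the scatterer. By \eqref{eq:convex}, the minimum $\sD$ of $d$ along this arc satisfies $|\sD|\asymp\cl$.

Consecutive encounters are at least a time $\tau_->0$ apart. By finite horizon, consecutive collisions are at most a time $\tau_+$ apart. A \emph{flight} is the arc between consecutive collisions.

We measure sets of trajectories by Lebesgue measure at any fixed time. Let $r$ be arclength on $\partial Q$. The flux through the set of collisions is $|v|^2\cos\vf\,dt\,dr\,d\vf\,d|v|$. The flux through the set $\{\dot d=0\}$ of near misses has bounded density in the variables $(t,r,d,|v|)$. Thus for encounters of either kind with $\cl\le d_0$,
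\begin{equation}\label{eq:flux}
\text{flux}\ \le\ C\,dt\,dr\,d\cl\,d|v|.
\end{equation}
For a time interval $I$, let $n_\eta(I)$ count the encounters in $I$ with $\cl\le2\eta$. Let $\Sigma(I)$ be the sum of $1/\cos\vf$ over the collisions in $I$. The flux formulas give
\begin{equation}\label{eq:count}
|n_\eta(I)|_1\le C\eta|I|,\qquad |\Sigma(I)|_{L^{3/2}}\le C(1+|I|).
\end{equation}

\subsection{Hyperbolicity}\label{hyp}

The computation below is a time-dependent version of those in \cite{Ch,DZ}. Let $u=(\delta x,\delta v)$ be a variation of a trajectory, taken at equal times. Let $e=v/|v|$, and let $w$ be a unit normal to $e$ which is continuous during flights and reflected at collisions. Put
\[
\xi=\delta x\cdot w,\qquad\zeta=\delta v\cdot w,\qquad\bn=(\bn_1,\bn_2)=(\delta x\cdot e,\ \delta v\cdot e).
\]
During a flight,
\begin{equation}\label{eq:flight}
(\dot\xi,\dot\zeta,\dot\bn_1,\dot\bn_2)=(\zeta,0,\bn_2,0)+O(\ve_0|u|).
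\end{equation}
At a collision with unit normal $n$, differentiation of the reflection law gives $\delta x^+=R_x\delta x^-$ and
\[
\delta v^+=R_x\delta v^-+\frac{2}{|v|\cos\vf}\Big(\mathcal K|v|^2\xi\,w+(E\cdot n)(\delta x^+\cdot n)\,n\Big).
\]
Since $n=\cos\vf\,e\pm\sin\vf\,w$, this means
\begin{equation}\label{eq:coll}
\xi^+=\xi^-,\quad \zeta^+=\zeta^-+\mathcal R\xi^-+O(\ve_0|u^-|),\quad \bn^+=\bn^-+O(\ve_0|u^-|),\quad \mathcal R\asymp\frac1{\cos\vf}.
\end{equation}
Flights and collisions preserve the form $\omega(u,u')=\delta x\cdot\delta v'-\delta v\cdot\delta x'$.

Let $\mathcal R_0>0$ be a uniform lower bound for $\mathcal R$. Set $\Lambda=1+\tau_-\mathcal R_0/2$ and $\theta=\Lambda^{-1/\tau_+}$. Choose a norm $|\cdot|_*$ in which the shears $\bn\mapsto(\bn_1+\tau\bn_2,\bn_2)$, $0\le\tau\le\tau_+$, have norm at most $\Lambda^{1/2}$. Fix a large constant $A$. Suppose that just before a collision at time $t_0$,
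\begin{equation}\label{eq:wide}
\xi^->0,\qquad0\le\zeta^-\le2A\xi^-,\qquad|\bn^-|_*\le\kappa\xi^-,\qquad\text{where }\sqrt{\ve_0}\le\kappa\le2A.
\end{equation}
By \eqref{eq:flight} and \eqref{eq:coll}, on the next flight $|u|\asymp\xi^-/\cos\vf$ and
\begin{equation}\label{eq:along}
\zeta\asymp|u|,\qquad c(t-t_0)\le\xi/\zeta\le C,\qquad|\bn|\le C\kappa\zeta.
\end{equation}
At the end of that flight $\xi\ge\Lambda\xi^-$ and $|\bn|_*\le\Lambda^{1/2}\kappa\xi^-+C\ve_0\xi$. Also $\zeta/\xi$ lies between two positive constants independent of $A$. Hence at the end of the flight,
\begin{equation}\label{eq:cone}
A^{-1}\le\zeta/\xi\le A,\qquad|\bn|_*\le\kappa|\xi|.
\end{equation}

We call a variation \emph{unstable} on a flight if \eqref{eq:cone} holds at the end of that flight with $\kappa=A$. It is then unstable on all later flights. A \emph{fan} is a variation with $\xi=0$ and $\bn=0$ at the beginning of a flight. From then on, a fan satisfies \eqref{eq:along} and \eqref{eq:cone} with $\kappa=\sqrt{\ve_0}$.

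\begin{lemma}\label{lem:hyp}
Let $M$ be the derivative of the flow from a time on one flight to a time $k$ flights later, and let $J=\|M\|$. If $\ve_0$ is small depending on $\sigma$, then:
\begin{itemize}
\item[(a)] $\|M^{-1}\|=J\ge c\Lambda^k$, and $|Mu|\asymp J|u|$ for unstable $u$;
\item[(b)] $|Mu|\le C_\sigma e^{\sigma k}|u|$ if $\xi$ vanishes at the end of the last of these flights, or of a later one;
\item[(c)] $|Mu\wedge Mu'|\le C_\sigma e^{\sigma k}J|u||u'|$ for all $u,u'$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Norms are comparable along a flight, so we may work at the ends of flights. Let $u$ be unstable with $\xi>0$, and let $|u'|\le c|u|$. Then $u\pm u'$ satisfy \eqref{eq:wide}. The $\xi$-components of their images are therefore positive and comparable to the norms of these images. Their sum is twice the $\xi$-component of $Mu$. Thus $|Mu'|\le C|Mu|$. Finally, $\|M^{-1}\|=\|M\|$ because $M$ is symplectic.

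(b) Number the flights $0,\dots,m$. Let $\tau_j$ be their durations and $\xi_j,\bn^{j}$ the values at their beginnings, so that $\xi_{m+1}=0$. On flight $j$ the norm of $u$ is comparable to $U_j=|\xi_j|+|\xi_{j+1}|+|\bn^j|$, and $\zeta=(\xi_{j+1}-\xi_j)/\tau_j+O(\ve_0U_j)$. By \eqref{eq:coll}, for $1\le j\le m$,
\[
(\mathcal R_j+\tau_j^{-1}+\tau_{j-1}^{-1})\xi_j=\tau_j^{-1}\xi_{j+1}+\tau_{j-1}^{-1}\xi_{j-1}+O\big(\ve_0(U_{j-1}+U_j)\big).
\]
So there is a uniform $q<1$ such that
\[
|\xi_j|\le q\max\{|\xi_{j-1}|,|\xi_{j+1}|\}+C\ve_0(U_{j-1}+U_j).
\]
By \eqref{eq:flight} and \eqref{eq:coll}, we also have
\[
|\bn^j|\le C(1+j)U_0+C\ve_0\sum_{i<j}(j-i)U_i.
\]
We may assume $qe^\sigma<1$. Multiply both inequalities by $e^{-\sigma j}$ and maximize over $j$. For $\bar U=\max_je^{-\sigma j}U_j$ this gives $\bar U\le C_\sigma(U_0+\ve_0\bar U)$, and (b) follows.

(c) The bound in (b) holds on a hyperplane. Hence the second singular value of $M$ is at most $C_\sigma e^{\sigma k}$.
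\end{proof}

\subsection{Cutting by singularities}

We use two kinds of one-parameter families of trajectories.
\begin{itemize}
\item[(I)] A short segment in $X$, at a fixed time, whose direction is close to $(w,w)$.
\item[(II)] The trajectories having an encounter with a given scatterer, parametrized by $r$. The time, speed and clearance $\cl\le d_0$ of the encounter are fixed, as are its kind and its orientation.
\end{itemize}
For type (I), initially $\xi\asymp\zeta\asymp|u|\asymp1$. For type (II), the outgoing variation has, up to sign, $\zeta=\mathcal K|v|$, $\xi\ge0$ and $|u|\asymp1$. We take $A$ so large that both are unstable on the first flight. By \eqref{eq:flight} and \eqref{eq:along}, $|\xi|\asymp|u|$ at every later encounter.

The next lemma is a standard counting argument. A similar one is used in \cite{Ca}.

\begin{lemma}\label{lem:cut}
Consider a family of type (I) or (II) with parameter $l$, and its first $k\ge1$ flights. At most $C^k$ parameters give a tangential collision, and $\int|u|\,dl\le C^k$ on each of these flights. The parameters for which a later encounter on these flights has $\cl\le\rho$ form a set of length at most $C^k\rho$.
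\end{lemma}

\begin{proof}
Let $N_j$ be the number of parameter intervals on which the collisions before flight $j$ are not tangential. On flight $j$ use the length $d\ell=|u|\,dl$, and let $L_j$ be the total length. Cut the intervals into at most $N_j+CL_j$ pieces of small fixed length.

On one piece, the flights continued through the scatterers are uniformly close to each other. Only boundedly many lifted scatterers can be encountered. If one of them is encountered with small clearance, then the corresponding minimum $\sD$ is a $C^1$ function on the piece. Its derivative with respect to $l$ is $\nabla d\cdot\delta x=\pm\xi$, evaluated at the time of the minimum. Thus $|d\sD/d\ell|\asymp1$.

Consequently $\sD$ has at most one zero on the piece, the set $\{|\sD|\le C\rho\}$ has length $O(\rho)$, and $\int|\sD|^{-1/2}d\ell\le C$. The next collision multiplies $|u|$ by $O(1/\cos\vf)$, which is $O(|\sD|^{-1/2})$ if it is nearly tangential. Therefore $N_{j+1}+L_{j+1}\le C(N_j+L_j)$. Since $dl\le C\,d\ell$, all the claims follow.
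\end{proof}

\begin{lemma}\label{lem:duhamel}
If $b\in\D$, then $\Lp(s,t)b$ is continuous and belongs to $W^{1,1}(X)$. Let $a,b\in\D$, and let $\Lp^l$ correspond to the force $E+l(E'-E)$, $0\le l\le1$. Then
\[
\frac{d}{dl}\langle\Lp^l(t,s_0)a,b\rangle=\int_{s_0}^t\big\langle\Lp^l(s,s_0)a,\ (E'-E)(s)\cdot\nabla_v\Lp^l(s,t)b\big\rangle\,ds.
\]
\end{lemma}

\begin{proof}
Identify $v$ with $R_xv$ on $\partial Q$. Then trajectories depend continuously on their initial points, also at tangential collisions. So $\Psi=\Lp(s,t)b$ is continuous, and it is locally Lipschitz away from trajectories with a tangential collision. By Lemmas~\ref{lem:hyp}(a) and~\ref{lem:cut}, a segment of type (I) contains finitely many such trajectories, and the integral of $|\nabla\Psi|$ over it is at most $C^{1+|t-s|}|b|_{\Lip}$. Thus $\Psi$ is absolutely continuous on these segments. Their directions span $\R^4$, so $\Psi\in W^{1,1}$.

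Now let $\Psi(s)=\Lp^l(s,t)b$. Along almost every trajectory of the force with parameter $l'$, this function is continuous at collisions and absolutely continuous between them. Its derivative there is $(l'-l)(E'-E)\cdot\nabla_v\Psi$. Integrating against $a$ gives
\[
\langle(\Lp^{l'}-\Lp^l)(t,s_0)a,b\rangle=(l'-l)\int_{s_0}^t\langle\Lp^{l'}(s,s_0)a,(E'-E)\cdot\nabla_v\Psi(s)\rangle\,ds.
\]
Divide by $l'-l$ and use dominated convergence.
\end{proof}

\subsection{Regularity of the stable and unstable directions}\label{fields}

Fix a time $s$ and a point $z\in X$. Number the flights of its trajectory backwards, so that flight $0$ contains the time $s$. Let $\vf_j$ be the angle of the collision at which flight $j$ begins. Let $J_j$ be the norm of the derivative of the flow from flight $j$ to time $s$. Then $J_j\asymp J_{j-1}/\cos\vf_{j-1}$.

Let $\Zu_k(z)\in\R^4$ be the value at time $s$ of the fan issued from the beginning of flight $k$. We normalize it by $\zeta=1$, taking $w=e^\perp$ at time $s$. Reversing time gives fields $\Zs_k$, again normalized by $\zeta=1$. Thus $\Zs_k$ has $\xi=0$ and $\bn=0$ at the end of the $k$th future flight.

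\begin{lemma}\label{lem:fields}
Near any interior point whose relevant collisions are not tangential, $\Zu_k$ is Lipschitz and
\[
|\Zu_k-\Zu_{k-1}|\le C_\sigma e^{\sigma k}J_k^{-1},\qquad |\nabla\Zu_k|\le C_\sigma e^{\sigma k}\sum_{j\le k}\frac1{\cos\vf_j}.
\]
\end{lemma}

\begin{proof}
Suppose we turn an unstable variation on flight $j$ by some angle, keeping it unstable, or turn it infinitesimally. By Lemma~\ref{lem:hyp}(a) and (c), its direction at time $s$ turns by at most that angle times
\begin{equation}\label{eq:turn}
C_\sigma e^{\sigma j}J_j^{-1}.
\end{equation}
By \eqref{eq:coll}, at the beginning of flight $k-1$ the two fans make an angle $O(\cos\vf_{k-1})$. This proves the first bound.

Up to a scalar, $\Zu_k$ is obtained from a fixed vector by applying flight matrices and collision matrices. Multiply each collision matrix by its $\cos\vf$. By {\bf(H1)} and {\bf(H2)}, every factor is then a uniformly Lipschitz function of the times, positions and velocities of the adjacent collisions. No factor shrinks the vector on which it acts by more than a constant.

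As functions of $z$, the data of the collision at the beginning of flight $j$ have gradient $O(J_j/\cos\vf_j)$. For $j\ge1$, the data at the end of flight $j$ have gradient $O(J_{j-1}/\cos\vf_{j-1})=O(J_j)$. Multiplying by \eqref{eq:turn} and summing over $j$ gives the second bound.
\end{proof}

Let $Z_*$ be the smooth field with $\xi=-1$, $\zeta=1$ and $\bn=0$.

\begin{lemma}\label{lem:trans}
There exist $A_1,\rho_0,c>0$ with the following property. If $z=(x,v)$ and $|y|\le\min\{\rho_0,d(x)/A_1\}$, then $\omega(\Zu_m(z+y),Z)\ge c$ for $Z=Z_*(z)$ and for $Z=\Zs_k(z)$, for all $m,k$.
\end{lemma}

\begin{proof}
Let $t^-$ be the time since the last collision of $z+y$, and $t^+$ the time until the next collision of $z$. By \eqref{eq:along} and its time reversal,
\[
\omega(\Zu_m(z+y),\Zs_k(z))\ge c(t^-+t^+)-C\ve_0-C|y|.
\]
The same bound holds for $Z_*$ with $t^+$ replaced by $1$.

Suppose that both $t^-$ and $t^+$ are smaller than a small fixed constant. On the arc from $z$ to its collision, either $d$ is convex by \eqref{eq:convex}, or $\dot d\le-|v|/4$ throughout. In both cases $\dot d(z)\le-c\,d(x)$. Similarly $\dot d(z+y)\ge c\,d(x)$. But $\dot d=v\cdot\nabla d$ is Lipschitz near $\partial Q$, so this is impossible if $A_1$ is large.
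\end{proof}

To remove the singularities, fix a smooth $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $\eta$ set
\[
\cu_k(z)=\chi\big(d(x)/3\eta\big)\prod\chi(\cl/\eta).
\]
The product is over the encounters before time $s$ on flights $0,\dots,k$, including the collisions at which these flights begin.

The function $\cu_k$ vanishes near trajectories with a tangential collision on these flights. Elsewhere, a factor can appear or disappear only where it equals $1$ or where the first factor vanishes. Hence $\cu_k$ is Lipschitz, and the fields $\Zu_j$, $j\le k$, are Lipschitz on its support. Moreover $\cu_k\to1$ almost everywhere as $\eta\to0$.

Let $n_j$ count the encounters of flight $j$ in the product which have $\cl\le2\eta$, and let $n_\partial$ be the indicator of $\{d\le6\eta\}$. A variation of size $|u|$ on flight $j$ changes the clearances of these encounters by $O(|u|)$. For a collision, this holds because $\delta\vf=O(|u|/\cos\vf)$. Therefore
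\begin{equation}\label{eq:cutoff}
|\nabla\cu_k|\le\frac C\eta\Big(n_\partial+\sum_{j\le k}J_jn_j\Big),\qquad
|\Zu_k\cdot\nabla\cu_k|\le\frac C\eta\Big(n_\partial+\sum_{j\le k}\Lambda^{-j}n_j\Big).
\end{equation}
The cutoffs $\cs_k$ for the future are defined in the same way.

\subsection{Mixing without force}

Baladi, Demers and Liverani \cite[Corollary 1.3]{BDL} proved the following for the unit speed billiard flow $\Phi^0_t$ and normalized Lebesgue measure on $Q\times S^1$. There are $C,\upsilon>0$ such that for all $a,b\in C^1(Q\times S^1)$, with no boundary condition, and all $t\ge0$,
\begin{equation}\label{eq:BDL}
\Big|\int a\;b\circ\Phi^0_t-\int a\int b\Big|\le Ce^{-\upsilon t}|a|_{C^1}|b|_{C^1}.
\end{equation}

\begin{lemma}\label{lem:mix}
There is $\lambda>0$ such that $|\langle\Lp_0(t)a-Pa,b\rangle|\le Ce^{-\lambda t}\|a\|\|b\|$ for $a,b\in\B$ and $t\ge0$.
\end{lemma}

\begin{proof}
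Replace $a,b$ by $S_\rho a,S_\rho b$ and apply \eqref{eq:BDL} at each speed. By \eqref{eq:S}, we obtain the bound $C(\rho+\rho^{-2}e^{-\upsilon v_-t/4})\|a\|\|b\|$. Now optimize in $\rho$.
\end{proof}

We decrease $\lambda$ so that $\lambda<\upsilon v_-/4$ and $\theta^{1/2}\le e^{-\lambda}$.

\section{Proof of Theorem~\ref{thm:uniform}}\label{uniform}

By \eqref{eq:S} and approximation in $L^1$, it suffices to consider $a,b\in\D$. Since $\sigma$ is arbitrary, we may prove the theorem with $N=C_\sigma e^{C\sigma(t-s_0)}$. The constants in $N$ may change from line to line.

Let $F=\Lp(s,s_0)a$ and $\Psi=\Lp(s,t)b$. We also regard $F$ as a function on trajectories, which does not depend on $s$. Its trace on the grazing set near time $t'$ is
\[
\sT(t')=\limsup_{\eta\to0}\ \eta^{-1}\int|F|\,n_\eta([t'-1,t']).
\]
By \eqref{eq:count}, $\sT(t')\le C|a|_\infty$. The theorem follows from the next two statements.

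\begin{proposition}\label{prop:ibp}
Let $Y$ be a Lipschitz vector field on $X$.
\begin{itemize}
\item[(i)] If $|y|\le\rho_0$ and $Y$ vanishes where $d<A_1|y|$, then
\[
|\langle F(\cdot+y),Y\cdot\nabla\Psi\rangle|\le N\big(|Y|_\infty+|\nabla Y|_1\big)\|a\|_{s-s_0}\|b\|.
\]
\item[(ii)] If $|a|_\infty\le1$, then, with the sum over integers $|j|\le C(1+t-s_0)$,
\[
|\langle F,Y\cdot\nabla\Psi\rangle|\le N|Y|_{\Lip}|b|_{\Lip}\Big(|a|_1^{1/3}+\theta^{s-s_0}\Var a+\int_{\partial X}|F|+\sum_j\theta^{\max\{j,0\}}\sT(s-j)\Big).
\]
\end{itemize}
\end{proposition}

\begin{lemma}\label{lem:trace}
There is $\nu\in(0,1/3]$, depending only on $Q$ and $v_\pm$, such that if $|a|_\infty\le1$ and $t'\ge s_0+2$, then
\[
\sT(t')\le C_\sigma e^{C\sigma(t'-s_0)}|a|_1^\nu+C\theta^{t'-s_0}\Var a.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:uniform} given Proposition~\ref{prop:ibp} and Lemma~\ref{lem:trace}]
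(a) Replacing $F$ by $q_\rho F$ changes $\langle F,\Psi\rangle$ by $O(\rho|a|_\infty|b|_\infty)$. For $|y|\le\rho$,
\[
\langle F(\cdot+y)-F,q_\rho\Psi\rangle=-\int_0^1\langle F(\cdot+ly),\,y\cdot\nabla(q_\rho\Psi)\rangle\,dl.
\]
Since $|\nabla q_\rho|_1\le C$, the term in which the derivative falls on $q_\rho$ is $O(\rho|a|_\infty|b|_\infty)$. To the other term we apply Proposition~\ref{prop:ibp}(i) with $Y=q_\rho y$. Averaging over $y$ proves (a).

(b) Use Lemma~\ref{lem:duhamel}, the mean value theorem in $l$, and Proposition~\ref{prop:ibp}(i) with $y=0$ and $Y=(0,E'-E)$.

(c) We argue in the same way, applying Proposition~\ref{prop:ibp}(ii) at each time $s'\in[s,t]$. By the flux formula, \eqref{eq:count} and H\"older's inequality,
\[
\int_s^t\!\int_{\partial X}|F|\,ds'\le C\int|F|\,\Sigma([s,t])\le N|a|_1^{1/3}.
\]
The traces with $s'-j\ge(s_0+s)/2+2$ are bounded by Lemma~\ref{lem:trace}. The others have $j>(s-s_0)/2-2$, so together they contribute at most $C\theta^{(s-s_0)/2}$.
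\end{proof}

\subsection{Integrating by parts: proof of Proposition~\ref{prop:ibp}}

Take $m=\lceil(t-s_0)/\tau_-\rceil+1$. Then $m$ flights reach back beyond $s_0$ and forward beyond $t$. In this proof $F$, $Z=\Zu_m$ and $\cu=\cu_m$ are evaluated at $z+y$, with $y=0$ in case (ii).

The field $\Zs_m$ is discontinuous. We replace it by the Lipschitz field
\[
\widetilde Z=Z_*+\sum_{k=0}^m\cs_k\,(\Zs_k-\Zs_{k-1}),\qquad\Zs_{-1}=Z_*.
\]
Since $\cs_k$ is nonincreasing in $k$, this is a convex combination of $Z_*,\Zs_0,\dots,\Zs_m$. It tends to $\Zs_m$ almost everywhere as $\eta\to0$. The factors $J_j\le CJ_k$ in the first bound of \eqref{eq:cutoff} are cancelled by the first bound of Lemma~\ref{lem:fields}. Thus, with $I^+=[s,s+(m+1)\tau_+]$,
\begin{equation}\label{eq:Ztilde}
|\nabla\widetilde Z|\le N\big(1+\Sigma(I^+)+\eta^{-1}n_\partial+\eta^{-1}n_\eta(I^+)\big).
\end{equation}

Set $g=\omega(Y,\widetilde Z)/\omega(Z,\widetilde Z)$. By Lemma~\ref{lem:trans}, $|g|\le C|Y|$. The field $\cu FgZ$ is Lipschitz and compactly supported in the interior of $X$, and $\Psi\in W^{1,1}$. Hence
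\begin{equation}\label{eq:ibp}
\int\cu F\,Y\cdot\nabla\Psi=\int\cu F\,(Y-gZ)\cdot\nabla\Psi-\int\Psi\,\dv(\cu FgZ).
\end{equation}
We let $\eta\to0$. The left side converges to the quantity we want to estimate.

In the first term on the right, $Y-gZ$ converges boundedly to a field which is $\omega$-orthogonal to $\Zs_m$. Since $\omega$ is invariant, this field has $\xi=0$ at the end of the $m$th future flight. By Lemma~\ref{lem:hyp}(b), the limit of this term is at most
\begin{equation}\label{eq:first}
N|Y|_\infty\int|F|\;|\nabla b|\circ\Phi_{s\to t}.
\end{equation}

For the second term, we have
\[
|\dv(\cu FgZ)|\le C|F||\nabla Y|+C|Y|\Big(|Z\cdot\nabla F|+|F|\big(|Z\cdot\nabla\cu|+|\nabla Z|+|\nabla\widetilde Z|\big)\Big).
\]
The field $Z$ is contracted by the backward flow. So, by invariance of Lebesgue measure,
\begin{equation}\label{eq:ZF}
\int|Z\cdot\nabla F|\le C\theta^{s-s_0}\Var a.
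\end{equation}
With $I^-=[s-(m+1)\tau_+,s]$, Lemma~\ref{lem:fields} and \eqref{eq:cutoff} give
\[
|\nabla Z|\le N\Sigma(I^-),\qquad|Z\cdot\nabla\cu|\le\frac C\eta\Big(n_\partial+\sum_{0\le j\le Cm}\theta^jn_\eta([s-j-1,s-j])\Big).
\]
By \eqref{eq:count}, these two functions and the right side of \eqref{eq:Ztilde} have $L^1$ norm at most $N$, uniformly in $\eta$. Bounding $|F|$ by $|a|_\infty$ proves (i).

For (ii) we keep $|F|$ inside the integrals. The integrals in \eqref{eq:first} and of $|F||\nabla Y|$ are controlled by $|a|_1$. The terms containing $\Sigma$ are at most $N|F|_{L^3}\le N|a|_1^{1/3}$, by \eqref{eq:count}. Since $F$ is continuous, $\eta^{-1}\int|F|n_\partial\to6\int_{\partial X}|F|$. The terms containing $n_\eta$ give the traces. \qed

\subsection{Estimating the trace: proof of Lemma~\ref{lem:trace}}

We thicken the grazing set in the unstable direction, an idea which goes back to Sinai and Chernov \cite{SC}.

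Fix a small $\tau_1$ with $5\tau_1<\min\{\tau_-,1\}$. It suffices to count the encounters in $I=[s+2\tau_1,s+3\tau_1]$, where $s\ge s_0$ and $|s-t'|\le2$. Continue the flight of a point $z$ at time $s$ through the scatterers. Let $\sD(z)$ be the minimum of $d$ over the time interval $[s,s+5\tau_1]$.

Let $O$ be the set where $|\sD|<d_1$ and the minimum is attained at a time $t_*\in(s+\tau_1,s+4\tau_1)$. We take $d_1$ small compared with $\tau_1^2$. By \eqref{eq:convex}, $O$ stays away from $\partial X$, and $\sD$ and $t_*$ have bounded gradients on $O$.

Put $Z=\Zu_m$ with $m=\lceil(s-s_0)/\tau_-\rceil+1$. On $O$ we have $Z\cdot\nabla\sD=\pm\xi(t_*)$, which has absolute value comparable to $1$. Its sign depends only on the side on which the scatterer is passed. Let $\varpi$ be this sign multiplied by a cutoff in $t_*$. We choose the cutoff equal to $1$ within $\tau_1/2$ of $I$, and equal to $0$ near $s+\tau_1$ and $s+4\tau_1$. For small $\eta$, every trajectory counted by $n_\eta(I)$ lies in $O$, with $|\varpi|=1$ and $|\sD|\le\eta_1:=C\eta$.

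Let $2\eta_1<\rho<d_1$. Let $H$ be the odd piecewise linear function which rises from $0$ to $1$ on $[0,\eta_1]$, returns to $0$ at $\rho$, and vanishes beyond $\rho$. Then
\[
\eta^{-1}\int|F|\,n_\eta(I)\le C\int_O|F|\,\varpi\,Z\cdot\nabla(H\circ\sD)+C\rho^{-1}|a|_1 .
\]
In the integral on the right, insert the cutoff $\cu_m$ with a new parameter $\eta'$, integrate by parts, and let $\eta'\to0$. The function $\varpi\,H\circ\sD$ extends by zero to a Lipschitz function, so there are no boundary terms. By Lemma~\ref{lem:fields}, \eqref{eq:count}, \eqref{eq:cutoff} and \eqref{eq:ZF}, the integral is at most
\[
C_\sigma e^{C\sigma m}|a|_1^{1/3}+C\theta^{s-s_0}\Var a+C\sum_{j\le m}\Lambda^{-j}\limsup_{\eta'\to0}\frac1{\eta'}\int_{O\cap\{|\sD|\le\rho\}}n_j .
\]

The last integral counts trajectories with two encounters. The earlier one lies on flight $j$, in a time window of length $C(j+1)$, and has clearance at most $2\eta'$. The later one occurs within $j+1$ flights and has clearance at most $C\rho$. Parametrize these trajectories by the earlier encounter, as in \eqref{eq:flux}, and apply Lemma~\ref{lem:cut} to the resulting families of type (II). This bounds the integral by $C(j+1)\eta'\min\{1,C^j\rho\}$.

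The sum over $j$ is therefore at most $C\rho^{\nu'}$, with $\nu'>0$ independent of $\sigma$. Now take $\rho=|a|_1^{1/2}$. If this is not less than $d_1$, the lemma follows from $\sT\le C$. \qed

\section{Proof of Theorem~\ref{thm:decay}}\label{decay}

Set
\[
\kappa=\nu/40,\qquad\beta=\nu/20,\qquad\gamma_0=\lambda\kappa/4.
\]
Given $\gamma\le\gamma_0$, we use Theorem~\ref{thm:uniform} with $\sigma=\gamma\nu/100$. Constants may now depend on $\gamma$.

Extend $E$ to an even function of time. Let $E^{[s]}$ be the force which equals $E$ up to time $s$, decreases linearly to zero on $[s,s+1]$, and vanishes afterwards. For small $\ve_1$ all these forces belong to $\F(\ve_0)$.

We may assume that $t$ is large and that $\|a\|=|\psi|_{C^2}=1$. We multiply $\psi$ by a cutoff in $|v|$ equal to $1$ on $[2v_-/3,3v_+/2]$, so that $\psi\in\D$ and $P\psi=0$. This changes none of the pairings below. Write $F(s)=\Lp(s,0)a$ and $\delta=e^{-\gamma t}$. Then
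\begin{equation}\label{eq:gaps}
N\le C\delta^{-\nu/100},\qquad\text{and}\qquad\theta^{\tau/2}\le e^{-\lambda\tau}\le\delta^4\quad\text{for }\tau\ge\kappa t.
\end{equation}

To prove \eqref{eq:crude}, first replace $E$ by $E^{[t/2]}$. By Theorem~\ref{thm:uniform}(b), this costs $CN\delta^{1/2}\|b\|$. Next smooth the solution at time $t/2+1$ with $\rho=\delta^2$, which costs $CN\delta^2\|b\|$ by Theorem~\ref{thm:uniform}(a). Lemma~\ref{lem:mix} bounds what remains by $C\delta^2\|b\|$.

For \eqref{eq:sharp} we use the times and scales
\[
t_1=0.7t,\quad t_2=0.75t,\quad t_3=0.8t,\qquad\rho=\delta^2,\quad\rho_1=\delta^{0.1},\quad\rho_2=\delta^{0.2}.
\]
Define
\[
a_1=S_{\rho_2}F(t_1),\qquad\bar f=j_{\rho_1}*Pa_1,\qquad h=S_\rho F(t_3)-\bar f.
\]
In the convolution defining $\bar f$, we regard $Pa_1$ as a function on $\T^2\times\R^2$. Thus $\bar f$ depends only on $|v|$, and
\[
|\bar f|_\infty\le1,\qquad|\bar f|_{C^k}\le C\rho_1^{-k}\ \ (k=1,2),\qquad|h|_\infty\le2,\qquad\Var h\le C\delta^{-2}.
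\]
By Theorem~\ref{thm:uniform}(a),
\begin{equation}\label{eq:split}
\langle F(t),\psi\rangle=\langle\Lp(t,t_3)\bar f,\psi\rangle+\langle\Lp(t,t_3)h,\psi\rangle+O(N\delta^2).
\end{equation}

\subsection{Approximating the solution by a function of the speed}

\begin{lemma}\label{lem:small}
$|h|_1\le C\delta^{0.09}$.
\end{lemma}

\begin{proof}
Let $b$ be supported in the support of $h$, with $|b|\le1$. Put
\[
b_3=S_\rho^*b,\qquad B=\Lp(t_2,t_3)b_3,\qquad b_2=S_{\rho_1}B.
\]
Since $\Var b_3\le C/\rho$, \eqref{eq:gaps} gives $\|b_3\|_{t_3-t_2}\le C$. Also $\|b_2\|\le C/\rho_1$ and $\|a_1\|\le C/\rho_2$.

We apply, in this order, Theorem~\ref{thm:uniform}(a) backwards in time, the same estimate forwards in time, Theorem~\ref{thm:uniform}(b) on $[t_1,t_2]$ with $E'=0$, and Lemma~\ref{lem:mix}:
\begin{align*}
\langle S_\rho F(t_3),b\rangle=\langle F(t_2),B\rangle&=\langle F(t_2),b_2\rangle+O(N\rho_1),\\
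\langle F(t_2),b_2\rangle&=\langle\Lp(t_2,t_1)a_1,b_2\rangle+O(N\rho_2/\rho_1),\\
\langle\Lp(t_2,t_1)a_1,b_2\rangle&=\langle\Lp_0(t_2-t_1)a_1,b_2\rangle+O\big(N\delta^{0.7}/(\rho_1\rho_2)\big),\\
\langle\Lp_0(t_2-t_1)a_1,b_2\rangle&=\langle Pa_1,b_2\rangle+O\big(\delta^4/(\rho_1\rho_2)\big).
\end{align*}
The function $S_{\rho_1}^*Pa_1$ equals $\bar f$ outside a $C\rho_1$-neighborhood of $\partial X$. Hence $\langle Pa_1,b_2\rangle=\langle\bar f,B\rangle+O(\rho_1)$.

On $[t_2,t_3]$ speeds change by $O(\delta^{0.75})$, so $\langle\bar f,B\rangle=\langle\bar f,b_3\rangle+O(\delta^{0.75}/\rho_1)$. Finally, $\langle\bar f,b_3\rangle=\langle\bar f,b\rangle+O(\rho/\rho_1)$ by \eqref{eq:S}. Altogether $|\langle h,b\rangle|\le CN\delta^{0.1}$.
\end{proof}

\subsection{Estimating the contribution of the remainder}

Let $s=(1-\kappa)t$ and $E'=E^{[s]}$. We apply Theorem~\ref{thm:uniform}(c) to $h/2$, with $s_0=t_3$. By Lemma~\ref{lem:small} and \eqref{eq:gaps},
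\[
|\langle(\Lp-\Lp')(t,t_3)h,\psi\rangle|\le CN(\delta^{0.09\nu}+\delta^2)\,\delta^{1-\kappa}\le C\delta^{1+\beta},
\]
since $0.09-0.025-0.01>0.05$.

Next we smooth $\Lp'(s+1,t_3)h$ at scale $\rho$. Since $\|h\|_{s-t_3}\le C$, this costs $CN\delta^2$. After time $s+1$ the force $E'$ vanishes, so Lemma~\ref{lem:mix} bounds the smoothed term by $C\rho^{-1}\delta^4$. Therefore
\begin{equation}\label{eq:rem}
|\langle\Lp(t,t_3)h,\psi\rangle|\le C\delta^{1+\beta}.
\end{equation}

\subsection{Estimating the contribution of the profile}

We have $\langle\bar f,\psi\rangle=0$. Differentiating $\bar f$ along trajectories gives
\[
\langle\Lp(t,t_3)\bar f,\psi\rangle=-\int_{t_3}^t\langle\Lp(t,s)(E(s)\cdot\nabla_v\bar f),\psi\rangle\,ds.
\]
Here $\|E(s)\cdot\nabla_v\bar f\|\le C\delta^{0.8}\rho_1^{-2}$. By Theorem~\ref{thm:uniform}(b), replacing $\Lp$ by $\Lp_0$ costs at most $CtN\delta^{1.4}\le C\delta^{1+\beta}$.

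The resulting term can be estimated without differentiating $\bar f$. Let
\[
\mathsf C_s(\tau)=\int_{Q\times S^1}(E(s)\cdot e)\;\psi\circ\Phi^0_\tau .
\]
Its derivative $\mathsf C_s'$ is the same correlation with $\psi$ replaced by $e\cdot\nabla\psi$. Since $E(s)\cdot e$ has mean zero, \eqref{eq:BDL} gives $|\mathsf C_s(\tau)|+|\mathsf C_s'(\tau)|\le C\ve e^{-\gamma s}e^{-\upsilon\tau}$. With $\tau=t-s$ and $p=|v|$,
\[
\langle\Lp_0(\tau)(E(s)\cdot\nabla_v\bar f),\psi\rangle=\int\bar f'(p)\,p\,\mathsf C_s(p\tau)\,dp=-\int\bar f(p)\big(\mathsf C_s(p\tau)+p\tau\,\mathsf C_s'(p\tau)\big)\,dp.
\]
This is at most $C\ve e^{-\gamma s}e^{-\lambda(t-s)}$ in absolute value, and its integral over $s$ is at most $C\ve e^{-\gamma t}$. Together with \eqref{eq:split} and \eqref{eq:rem}, this proves \eqref{eq:sharp}. \qed

\section{Proofs of Applications: Landau Damping and the Penrose Condition}\label{vlasov}

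Constants may now depend on $K$ and $\mu$. Note that $|\sK g|_{C^4}\le C\sup|\langle g,\psi\rangle|$, where the supremum is over $\psi$ of mean zero on $Q$ with $|\psi|_{C^2}\le1$. Also $\|\nabla\phi\cdot\nabla_v\mu\|\le C|\phi|_{C^2}$.

\subsection{The linearized equation}

\begin{lemma}\label{lem:volterra}
Assume {\bf(P)}. There is $\gamma_1>0$ such that every continuous $C^3$-valued solution of $\phi-G*\phi=\phi_0$ on an interval $[0,T]$ satisfies
\[
|\phi(t)|_{C^3}\le|\phi_0(t)|_{C^3}+C\int_0^te^{-\gamma_1(t-s)}|\phi_0(s)|_{C^3}\,ds.
\]
\end{lemma}

\begin{proof}
We have $P(\nabla\phi\cdot\nabla_v\mu)=0$, and differentiating $G(\tau)$ in $\tau$ replaces $K$ by $v\cdot\nabla_yK$. By Lemma~\ref{lem:mix}, both $G(\tau)$ and $G'(\tau)$ are $O(e^{-\lambda\tau})$ as operators from $C^3$ to $C^4$. So on $\operatorname{Re}z\ge-\lambda/2$ the operator $\widehat G(z)$ is analytic, compact on $C^3$, and of norm $O(1/(1+|z|))$.

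By {\bf(P)} and the Fredholm alternative, $(1-\widehat G)^{-1}$ is bounded on some half-plane $\operatorname{Re}z\ge-\gamma_1$, with $0<\gamma_1\le\lambda/2$. The resolvent kernel of the equation has Laplace transform $\widehat G+\widehat G^2(1-\widehat G)^{-1}$. The second term is $O((1+|z|)^{-2})$, so it can be inverted on the line $\operatorname{Re}z=-\gamma_1$. Hence the resolvent kernel is $O(e^{-\gamma_1\tau})$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Fix $\gamma<\min\{\gamma_0,\gamma_1\}$. We normalize the norms so that $|\nabla\phi|_{C^2}\le|\phi|_{C^3}$.

\smallskip\noindent\emph{A priori estimate.}
Suppose that a solution on $[0,T]$ satisfies
\begin{equation}\label{eq:boot}
|\phi(t)|_{C^3}\le\ve e^{-\gamma t},\qquad|\phi(t)-\phi(s)|_{C^3}\le|t-s|,
\end{equation}
with $\ve$ small. Extend $\phi$ to $t>T$ by $\phi(T)e^{-\gamma(t-T)}$, so that Theorem~\ref{thm:decay} applies. By \eqref{eq:mild}, $\phi-G*\phi=\phi_1+\phi_2$, where
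\[
\phi_1(t)=\sK\Lp(t,0)g_0,\qquad\phi_2(t)=\int_0^t\sK\big(\Lp(t,s)-\Lp_0(t-s)\big)\big(\nabla\phi(s)\cdot\nabla_v\mu\big)\,ds.
\]
By \eqref{eq:sharp}, $|\phi_1(t)|_{C^3}\le C\|g_0\|e^{-\gamma t}$.

We estimate the integrand of $\phi_2$ in two ways. One is Theorem~\ref{thm:uniform}(b). The other is \eqref{eq:sharp}, applied to the zero force and to $E(s+\cdot)$, whose amplitude is $\ve e^{-\gamma s}$. This gives
\begin{align*}
|\phi_2(t)|_{C^3}&\le C\ve\int_0^te^{-\gamma s}\min\big\{\ve e^{\gamma(t-s)},\ e^{-(1+\beta)\gamma(t-s)}+\ve e^{-\gamma t}\big\}\,ds\\
&\le C\ve e^{-\gamma t}\Big(\int_0^\infty\min\{\ve e^{2\gamma\tau},e^{-\beta\gamma\tau}\}\,d\tau+\ve/\gamma\Big).
\end{align*}
The last bracket tends to zero with $\ve$. By Lemma~\ref{lem:volterra},
\[
|\phi(t)|_{C^3}\le\big(C_1\|g_0\|+o(\ve)\big)e^{-\gamma t},
\]
uniformly in $T$. We take $\ve=4C_1\|g_0\|$. For small $\ve_*$, the first bound in \eqref{eq:boot} then holds with $\ve/2$ in place of $\ve$.

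\smallskip\noindent\emph{Existence and uniqueness.}
Given a potential $\phi$, define $f$ by \eqref{eq:mild} and put $\mathcal T\phi=\sK f$. By Theorem~\ref{thm:uniform}(b), for potentials whose forces agree with elements of $\F$ on $[0,T]$,
\begin{equation}\label{eq:contract}
|\mathcal T\phi(t)-\mathcal T\phi'(t)|_{C^2}\le C_T\int_0^t|\phi-\phi'|_{C^2}\,ds,
\end{equation}
and the left side may also be taken in $C^3$. Gronwall's inequality gives uniqueness.

If $\phi$ satisfies \eqref{eq:boot}, then $|f-\mu|\le C\ve$. Moreover $\partial_t\mathcal T\phi(t,x)=\langle f-\mu,v\cdot\nabla_yK(x,\cdot)\rangle$. Hence $\mathcal T\phi$ is Lipschitz in time, with values in $C^3$ and constant $C\ve\le1$.

Suppose we have a solution on $[0,T]$ satisfying \eqref{eq:boot} with $\ve/2$. For $T=0$ this holds if $C_1$ is large. All its $1$-Lipschitz continuations to $[0,T+T_0]$ satisfy \eqref{eq:boot}, where $T_0>0$ is bounded below for $T$ in bounded sets. These continuations form a complete metric space which $\mathcal T$ preserves. By \eqref{eq:contract}, an iterate of $\mathcal T$ is a contraction, so the solution extends to $[0,T+T_0]$. The a priori estimate restores the bound $\ve/2$, and we can repeat the argument. This gives a global solution with the stated decay of $\phi$.

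\smallskip\noindent\emph{Weak convergence.}
After multiplying $b$ by a cutoff in $|v|$, we may assume $b\in\B$. Applying \eqref{eq:crude} to each term of \eqref{eq:mild} gives
\[
|\langle f(t)-\mu,b-Pb\rangle|\le C\ve e^{-\gamma t/3}|b|_{C^1}.
\]
Since $\langle\mu,E\cdot\nabla_vPb\rangle=0$, we also have
\[
\Big|\frac d{dt}\langle f(t)-\mu,Pb\rangle\Big|=|\langle f(t)-\mu,E\cdot\nabla_vPb\rangle|\le C\ve e^{-\gamma t}|b|_{C^1}.
\]
So the uniformly bounded functions $Pf(t)$ converge weakly to a bounded function $f_\infty(|v|)$, and the stated rate follows. \qed

\subsection{Proof of Theorem~\ref{thm:penrose}}

If $|\mu|_{C^2}$ is small, then $\|\widehat G(z)\|<1$ on $\operatorname{Re}z\ge0$ by Lemma~\ref{lem:mix}.

Now let $K$ be repulsive, and let $\mu\not\equiv0$ be nonincreasing. Suppose $\phi=\widehat G(z)\phi$ with $\operatorname{Re}z\ge0$. If $\phi$ is constant on $Q$, then $\widehat G(z)\phi=0$ and so $\phi=0$. Assume therefore that $\phi$ is not constant on $Q$.

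The mean zero functions
\[
\varrho_T=\int_0^Te^{-z\tau}\int\Lp_0(\tau)(\nabla\phi\cdot\nabla_v\mu)\,dv\,d\tau
\]
converge in the dual of $C^1(Q)$ as $T\to\infty$, and $\int K(\cdot,y)\varrho_T(y)\,dy\to\phi$ in $C^1$. Since $K$ is repulsive, the limit $I(z)$ of $\int_Q\varrho_T\bar\phi$ is real and nonnegative.

Let $\mathsf C(\tau)$ be the autocorrelation function of $\phi$ minus its mean, under the unit speed flow. It is positive definite, and it is even because the flow is reversible. It decays exponentially by \eqref{eq:BDL}. Thus $\mathsf C(\tau)=\int e^{i\omega\tau}S(\omega)\,d\omega$, where $S\ge0$ is even, real analytic and not identically zero. We have
\[
\langle\Lp_0(\tau)(\nabla\phi\cdot\nabla_v\mu),\bar\phi\rangle=-\int\mu'(p)\,p\,\mathsf C'(p\tau)\,dp.
\]
Taking the Laplace transform, we find for $\operatorname{Re}z>0$ that
\[
I(z)=-\int\frac{\omega^2}{z^2+\omega^2}\,\widetilde S(\omega)\,d\omega,\qquad\widetilde S(\omega)=\int|\mu'(p)|\,S(\omega/p)\,\frac{dp}p.
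\]
On the imaginary axis, $I(z)$ is the boundary value of this expression.

The zeros of $S$ are isolated, and $\mu'\ne0$ on some interval. Hence the continuous function $\widetilde S$ is strictly positive for $\omega\ne0$. There are now three cases.
\begin{itemize}
\item If $z$ is real, then $I(z)<0$.
\item If $z$ is not real and $\operatorname{Re}z>0$, then $\operatorname{Im}z^2\ne0$, and so $\operatorname{Im}I(z)\ne0$.
\item If $z=i\omega_0\ne0$, then $|\operatorname{Im}I(z)|=\pi|\omega_0|\widetilde S(\omega_0)\ne0$.
\end{itemize}
Each case contradicts $I(z)\ge0$. This proves {\bf(P)}. \qed

\begin{thebibliography}{IPWW}

\bibitem[BLS]{BLS} W. Bahsoun, C. Liverani and F. M. S\'elley, \emph{Globally coupled Anosov diffeomorphisms: statistical properties}, Comm. Math. Phys. 400 (2023).

\bibitem[BDL]{BDL} V. Baladi, M. F. Demers and C. Liverani, \emph{Exponential decay of correlations for finite horizon Sinai billiard flows}, Invent. Math. 211 (2018), 39--177.

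\bibitem[Be]{Be} J. Bedrossian, \emph{Nonlinear echoes and Landau damping with insufficient regularity}, Tunis. J. Math. 3 (2021).

\bibitem[BMM]{BMM} J. Bedrossian, N. Masmoudi and C. Mouhot, \emph{Landau damping: paraproducts and Gevrey regularity}, Ann. PDE 2 (2016).

\bibitem[Ca]{Ca} R. Castorrini, \emph{Mean-field limit and Vlasov equation for a Gaussian-thermostatted Lorentz gas}, arXiv:2610.27992.

\bibitem[CI]{CI} L. Cesbron and M. Iacobelli, \emph{Global well-posedness of Vlasov--Poisson-type systems in bounded domains}, arXiv:2108.11209.

\bibitem[CHR]{CHR} Y. Chaubet, D. Han-Kwan and G. Rivi\`ere, \emph{Nonlinear chaotic Vlasov equations}, arXiv:2407.04426.

\bibitem[Ch]{Ch} N. Chernov, \emph{Sinai billiards under small external forces}, Ann. Henri Poincar\'e 2 (2001), 197--236.

\bibitem[CD]{CD} N. Chernov and D. Dolgopyat, \emph{Brownian Brownian motion I}, Mem. Amer. Math. Soc. 198 (2009).

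\bibitem[DZ]{DZ} M. F. Demers and H.-K. Zhang, \emph{A functional analytic approach to perturbations of the Lorentz gas}, Comm. Math. Phys. 324 (2013), 767--830.

\bibitem[FR]{FR} E. Faou and F. Rousset, \emph{Landau damping in Sobolev spaces for the Vlasov-HMF model}, Arch. Ration. Mech. Anal. 219 (2016).

\bibitem[HV]{HV} H. J. Hwang and J. J. L. Vel\'azquez, \emph{Global existence for the Vlasov--Poisson system in bounded domains}, Arch. Ration. Mech. Anal. 195 (2010).

\bibitem[IPWW]{IPWW} A. D. Ionescu, B. Pausader, X. Wang and K. Widmayer, \emph{Nonlinear Landau damping and wave operators in sharp Gevrey spaces}, arXiv:2405.04473.

\bibitem[KL]{KL} G. Keller and C. Liverani, \emph{Stability of the spectrum for transfer operators}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 28 (1999), 141--152.

\bibitem[Ki]{Ki} C. Kim, \emph{Nonlinear asymptotic stability of inhomogeneous steady solutions to boundary problems of Vlasov--Poisson equation}, arXiv:2210.00677.

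\bibitem[La]{La} L. D. Landau, \emph{On the vibrations of the electronic plasma}, J. Phys. USSR 10 (1946), 25--34.

\bibitem[LZ]{LZ} Z. Lin and C. Zeng, \emph{Small BGK waves and nonlinear Landau damping}, Comm. Math. Phys. 306 (2011).

\bibitem[MV]{MV} C. Mouhot and C. Villani, \emph{On Landau damping}, Acta Math. 207 (2011), 29--201.

\bibitem[Pe]{Pe} O. Penrose, \emph{Electrostatic instabilities of a uniform non-Maxwellian plasma}, Phys. Fluids 3 (1960), 258--265.

\bibitem[Ru]{Ru} D. Ruelle, \emph{Differentiation of SRB states}, Comm. Math. Phys. 187 (1997), 227--241.

\bibitem[SC]{SC} Ya. G. Sinai and N. Chernov, \emph{Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls}, Russian Math. Surveys 42 (1987), 181--207.

\end{thebibliography}

\end{document}
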